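\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{question}[prop]{Question}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\inv}{^{-1}}
\newcommand{\se}{\subseteq}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Locating compact open normal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish two sharp results, on the existence and on the size of
compact open normal subgroups. First, a compactly generated totally
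disconnected locally compact group either has such a subgroup or has an
at least exponential F\o lner function. In the latter case, return
probabilities decay at least as fast as $\exp(-cn^{1/3})$. This settles
the gap problems for isoperimetry and for return probabilities in the
non-discrete case, and both bounds are attained.

Secondly, if a subgroup $H$ of any group meets each of its conjugates in
index at most $n$, then some normal subgroup $N$ satisfies
$[H:H\cap N]\,[N:H\cap N]\leq n^2$. This bound for the theorem of
Schlichting and Bergman--Lenstra is optimal up to a constant factor.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection*{On isoperimetry}
Which geometric conditions force a locally compact group to be discrete
up to a compact kernel? If $G$ is compactly generated and totally
disconnected, the geometry in question is that of a
\textbf{Cayley--Abels graph}: a connected locally finite graph on which
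$G$ acts vertex-transitively with compact open stabilisers. Every
connected locally finite vertex-transitive graph is a Cayley--Abels graph
of its own automorphism group.

The classical answer is V.~Trofimov's. If the graph has polynomial
growth, then $G$ has a compact open normal subgroup (\cite{Trofimov}; see
also~\cite{Losert}). R.~Tessera and M.~Tointon~\cite{TT-finitary} have
shown that polynomial growth at one large scale is enough. A conjecture
of Trofimov would have extended the conclusion to all graphs of
subexponential growth, but Y.~Cornulier~\cite{Cornulier} found a
counterexample.

\medskip

We show that the expected threshold between the exponential and the
subexponential does exist, provided one measures F\o lner sets instead of
balls. For a set $F$ of vertices, let $\partial F$ be the set of edges
with exactly one endpoint in $F$. The \textbf{F\o lner function} assigns
to $n$ the least size of a non-empty set $F$ with
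$|\partial F|\leq |F|/n$.

\begin{ithm}\label{thm:gap}
Let $G$ be a compactly generated totally disconnected locally compact
group and let $\Gamma$ be a Cayley--Abels graph for $G$. Then at least
one of the following holds.
\begin{enumerate}[(i)]
\item $G$ has a compact open normal subgroup.

\item There is $c>0$ such that every non-empty finite set $F$ of vertices
satisfies
\begin{equation}\label{eq:iso}
|\partial F|\ \geq\ c\,\frac{|F|}{\log(2|F|)}.
\end{equation}
Equivalently, the F\o lner function of $\Gamma$ is at least exponential.
\end{enumerate}
\end{ithm}

\begin{icor}\label{cor:graphs}
Let $\Gamma$ be a connected locally finite vertex-transitive graph. Then
at least one of the following holds.
\begin{enumerate}[(i)]
\item $\Aut(\Gamma)$ preserves a partition into finite blocks, and the
group induced on the set of blocks has finite stabilisers. In particular
$\Gamma$ is quasi-isometric to a Cayley graph.

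\item $\Gamma$ satisfies~\eqref{eq:iso}, and the lazy simple random walk
satisfies $p_n(x,y)\leq C\exp(-c\,n^{1/3})$ for some $C,c>0$ and all
$n,x,y$.
\end{enumerate}
\end{icor}

Neither estimate can be improved. Let $\ZZ$ act on $\FF_2(\!(\tau)\!)^2$
through multiplication by $(\tau,\tau\inv)$. The semi-direct product has
no compact open normal subgroup. One of its Cayley--Abels graphs is a
Cayley graph of the lamplighter group $(\ZZ/2)\wr\ZZ$, whose F\o lner
function is exponential and whose return probabilities are of type
$\exp(-n^{1/3})$ (see~\cite[\S\,15]{Woess}).

\smallskip

These are the two thresholds in R.~Grigorchuk's gap conjectures for the
F\o lner function and for return probabilities, which predict that a
finitely generated group obeys both estimates unless it is virtually
nilpotent (see~\cite{Grigorchuk-Milnor} and~\cite[\S\,3]{Grigorchuk-gap}).
We have nothing to add about discrete groups. The results above dispose of
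all the other totally disconnected groups, and so reduce these problems
for vertex-transitive graphs to graphs quasi-isometric to Cayley graphs.
To our knowledge, the only earlier results in this direction come from
the theory of polynomial growth quoted above.

Theorem~\ref{thm:gap} is not a statement about volume growth. The
inequality of Coulhon and Saloff-Coste~\cite{CSC,TT-sharp} turns growth
$\exp(n^\beta)$ into the lower bound $\exp(cn^\beta)$ for the F\o lner
function. It gives~\eqref{eq:iso} only for exponential growth, which
fails in Cornulier's example.

\subsection*{Subgroups close to normal subgroups}
The same tools also determine how far one must look for the normal
subgroup. Let $H$ be a subgroup of an abstract group $G$ and suppose that
$[H:H\cap gHg\inv]\leq n$ for all $g\in G$. A theorem of
G.~Schlichting~\cite{Schlichting}, found independently by G.~Bergman and
H.~Lenstra~\cite{BL}, provides a normal subgroup $N$ commensurate with
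$H$. The two indices can be bounded in terms of $n$ alone, and the problem
is to find the true bound. Analogous problems for subsets and for
subspaces are studied in~\cite{BPP} and~\cite{KP}. For subgroups, we are
not aware of an earlier polynomial bound.

\begin{ithm}\label{thm:close}
Let $G$ be a group and $H$ a subgroup such that
$[H:H\cap gHg\inv]\leq n$ for all $g\in G$. Then $G$ has a normal
subgroup $N$ with
$$[H:H\cap N]\cdot[N:H\cap N]\ \leq\ n^2.$$
More generally, for every real $t>1$ there is a normal subgroup $N$ with
$$[H:H\cap N]\cdot[N:H\cap N]^{t-1}\ \leq\ n^t.$$
\end{ithm}

The bound $n^2$ cannot be replaced by anything less than $n^2/60$ for
infinitely many $n$, see Example~\ref{ex:sharp}. A special case is the
following polynomial counterpart of B.~H.~Neumann's
theorem~\cite{Neumann} on groups with bounded conjugacy classes.

\begin{icor}\label{cor:BFC}
If all conjugacy classes of a group $G$ have at most $n$ elements, then
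$G$ has a normal subgroup $K$ with $[G:K]\cdot|[G,K]|\leq n^2$.
\end{icor}

\subsection*{Filters and canonical subgroups}
Our point of departure is the argument by which P.-E.~Caprace and
N.~Monod analyse filtering families of normal
subgroups~\cite[Proposition~2.5]{CM}, and which they trace back
to~\cite{BM}. A non-discrete normal subgroup of a group acting faithfully
on a Cayley--Abels graph must permute the neighbours of the base vertex
non-trivially. The elements of the stabiliser that do so form a compact
set, so this behaviour survives in the limit.

We apply that argument to subgroups which are only \emph{almost} normal.
To a F\o lner set we attach a canonical open subgroup of each vertex
stabiliser, by maximising its measure against the size of its orbits. If
this subgroup fixes the neighbours of the vertex, a slightly smaller one
turns out to be normal. If it does not, compactness provides a limit
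element whose normal closure is locally elliptic. A variant of Milnor's
lemma~\cite{Milnor} then places that element in a compact normal subgroup.
Dividing by the latter lowers the degree of the graph, and we conclude by
induction on the degree, as in~\cite{RW}.

The canonical subgroups are modelled on the Harder--Narasimhan filtration
and on the measuring argument of Chermak and Delgado~\cite{CD}. Their
uniqueness rests on K.~Ball's convolution inequality~\cite{Ball}, which
J.~Bennett and E.~Jeong~\cite[\S\,6]{BJ} used to show that
Brascamp--Lieb inequalities for homomorphisms of finite groups are
extremised by subgroups. We need a version for permutation actions and
prove it in the language of entropy (compare~\cite{CCE}).
Theorem~\ref{thm:close} uses this version together with the qualitative
theorem of Schlichting.


\section{Basic tools}

\subsection*{Cayley--Abels graphs}
Until the end of Section~\ref{sec:gap}, $G$ is a totally disconnected
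locally compact group and $\Gamma$ is a Cayley--Abels graph for $G$, of
degree $d$ and with vertex set $V$. Graphs are simple. The action need not
be faithful.

We write $B(x,r)$ for the ball of radius $r$ around $x$, $G_x$ for the
stabiliser of $x$ and $G_x^{[r]}$ for the pointwise stabiliser of
$B(x,r)$. Fix a vertex $o$ and put $U=G_o$ and $U^{[r]}=G_o^{[r]}$. Let
$\mu$ be the left Haar measure with $\mu(U)=1$. The set
$$\Sigma=\{g\in G \mid go\in B(o,1)\}$$
is compact, open and symmetric, and $\Sigma^r=\{g \mid go\in B(o,r)\}$ for
$r\geq 1$. Logarithms are natural and $\Ent$ denotes Shannon entropy.

We call $\Gamma$ \textbf{thin} if~\eqref{eq:iso} fails for every $c>0$,
that is, if
$$\inf_F\ \frac{|\partial F|\,\log(2|F|)}{|F|}\ =\ 0.$$
Thus Theorem~\ref{thm:gap} states that $G$ has a compact open normal
subgroup when $\Gamma$ is thin. The first lemma is a known
fact~\cite{SW}.

\begin{lem}\label{lem:unimodular}
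If $\Gamma$ is thin, then $G$ is unimodular.
\end{lem}

\begin{proof}
Choose $F$ with $|\partial F|<|F|$ and let $x,y$ be adjacent. The
$G$-orbit of the oriented edge $(x,y)$ has $a=|G_xy|$ edges starting at
each vertex and $b=|G_yx|$ edges ending at each vertex. Counting those
which leave or enter $F$ gives $|a-b|\,|F|\leq|\partial F|$. Hence $a=b$
and $\mu(G_x)=\mu(G_y)$. By connectedness, all conjugates of $U$ have the
same measure.
\end{proof}

If $K$ is a compact normal subgroup, let $\Gamma/K$ be the graph whose
vertices are the $K$-orbits, two distinct orbits being adjacent if they
contain adjacent vertices. It is again a Cayley--Abels graph for $G$.

\begin{lem}\label{lem:quotient}
If $\Gamma$ is thin, then so is $\Gamma/K$. If $K\cap U$ is not contained
in $U^{[1]}$, then $\Gamma/K$ has degree less than $d$.
\end{lem}

\begin{proof}
Let $\bar F$ be the image of a finite set $F$. Then
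$|F|/|Ko|\leq|\bar F|\leq|F|$. An edge of $\Gamma/K$ lifts to an edge
starting at any prescribed vertex of its initial orbit, so that
$|\partial\bar F|\leq|\partial F|$. This proves the first assertion. The
same lifting shows that each neighbour of $Ko$ is the image of a neighbour
of $o$. Under the second hypothesis, two neighbours of $o$ have the same
image.
\end{proof}

\subsection*{Locally elliptic normal subgroups}
A locally compact group is \textbf{locally elliptic} if each of its
compact subsets lies in a compact subgroup. The next statement is an
isoperimetric version of Milnor's lemma.

\begin{prop}\label{prop:Milnor}
Assume that $\Gamma$ is thin and let $M$ be a locally elliptic closed
normal subgroup of $G$. Then $M\cap U$ is contained in a compact normal
subgroup of $G$.
\end{prop}

\begin{proof}
Let $M_j$ be generated by the groups $M\cap G_x$ with $x\in B(o,j)$. It is
compact, open in $M$ and normalised by $U$. Moreover $gM_jg\inv\leq
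M_{j+1}$ for $g\in\Sigma$. If $M_j=M_{j+1}$ for some $j$, then $M_j$ is
normal and we are done. We assume that this never happens; in particular
$G$ is not compact and $\Gamma$ is infinite.

For each $j\geq0$, choose $h_j\notin M_j$ in one of the groups
$M\cap G_x$ with $x\in B(o,j+1)$. Then $h_j\in\Sigma^{2j+2}$. The compact
open subgroups $P_j=M_jU$ satisfy $P_j\cap M=M_j$, and therefore
$h_j\in P_{j+1}\setminus P_j$.

Let $F$ be a non-empty finite set, put $\varepsilon=|\partial F|/|F|>0$
and let $\tilde F=\{g \mid go\in F\}$, so that $\mu(\tilde F)=|F|$. Fix
$s\in\Sigma$. If $g\in\tilde F$ and $gs\notin\tilde F$, then $(go,gso)$ is
an edge of $\partial F$. Each such edge accounts for a set of elements $g$
of measure at most one. Since $\mu$ is right invariant by
Lemma~\ref{lem:unimodular}, it follows that
\begin{equation}\label{eq:translate}
\mu\{g\in\tilde F \mid gh\notin\tilde F\}\ \leq\ r\,|\partial F|
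\qquad(h\in\Sigma^r).
\end{equation}

Suppose $j+1\leq 1/(4\varepsilon)$. In each left coset of $P_{j+1}$,
select a left coset of $P_j$ whose intersection with $\tilde F$ has
largest measure, and let $A$ be the union of these intersections. The sets
$A$ and $Ah_j$ are disjoint, so~\eqref{eq:translate} gives
$$2\mu(A)\ \leq\ |F|+(2j+2)|\partial F|\ \leq\ \tfrac32|F|.$$
Now let $g$ be uniformly distributed in $\tilde F$. The entropy of a
distribution is at least minus the logarithm of its largest atom. Together
with Jensen's inequality, this yields
$$\Ent(gP_j\mid gP_{j+1})\ \geq\ -\log\frac{\mu(A)}{|F|}\ \geq\
\log\tfrac43.$$
Summing over $j$ and recalling that $P_0=U$, we obtain
$$\log|F|\ =\ \Ent(gU)\ \geq\
\Big\lfloor\frac1{4\varepsilon}\Big\rfloor\log\tfrac43.$$
Thus $\varepsilon\log(2|F|)\geq\frac18\log\frac43$ when
$\varepsilon\leq\frac18$, and the same bound is obvious when
$\varepsilon>\frac18$. This contradicts thinness.
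\end{proof}

\subsection*{From F\o lner sets to measures}
A \textbf{Reiter family} with parameters $(\delta,k)$, where $\delta>0$
and $k\geq1$, is a family $(\nu_x)_{x\in V}$ of probability measures on
$V$ such that
$$g\nu_x=\nu_{gx},\qquad |\supp\nu_x|\leq e^k,\qquad
\|\nu_x-\nu_y\|_1\leq\delta$$
for all $g\in G$ and all adjacent $x,y$. Note that $\nu_x$ is
$G_x$-invariant. Averaging a F\o lner set over $G_x$ would achieve this
invariance, but might enlarge the support too much. Intersecting two
random translates avoids the difficulty.

\begin{lem}\label{lem:Reiter}
If $\Gamma$ is infinite and thin, then there are Reiter families with
$\delta k$ arbitrarily small.
\end{lem}

\begin{proof}
Let $F$ be a non-empty finite set and
$\varepsilon=|\partial F|/|F|\geq1/|F|$. Put $S_x=\{g \mid x\in gF\}$.
This is a disjoint union of $|F|$ left cosets of vertex stabilisers, so
$\mu(S_x)=|F|$ by unimodularity. If $x,y$ are adjacent and
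$g\in S_x\setminus S_y$, then $(g\inv x,g\inv y)$ is an edge of
$\partial F$; hence $\mu(S_x\setminus S_y)\leq|\partial F|$.

Let $u_{g,h}$ be the uniform probability measure on $gF\cap hF$, when this
set is non-empty, and define
$$\lambda_x=\frac1{|F|^2}\int_{S_x\times S_x}u_{g,h}\,d\mu(g)\,d\mu(h).$$
This family of probability measures is equivariant, and
$\|\lambda_x-\lambda_y\|_1\leq4\varepsilon$ for adjacent $x,y$. The
function $q_x(z)=\mu(S_x\cap S_z)/|F|$ satisfies
$$\sum_zq_x(z)=|F|,\qquad q_x(x)=1,\qquad \lambda_x(z)\leq q_x(z)^2.$$
Consequently the set $Z_x=\{z \mid q_x(z)\geq|F|^{-2}\}$ contains $x$ and
has at most $|F|^3$ elements, and
$\lambda_x(V\setminus Z_x)\leq 1/|F|\leq\varepsilon$. Move the mass of
$V\setminus Z_x$ to the point $x$. The result is a Reiter family with
$\delta=8\varepsilon$ and $k=3\log(2|F|)$.
\end{proof}


\section{Canonical open subgroups}\label{sec:canonical}

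A \textbf{weight} is a finitely supported function $w:V\to[0,\infty)$. For
a compact open subgroup $A$, set
$$\Phi_w(A)\ =\ \log\mu(A)-\sum_{z\in V}w(z)\log|Az|.$$
Let $E$ be a compact open subgroup which preserves $w$, and let $E_0$ be
the kernel of its action on $\supp w$. For an open subgroup $A\leq E$ we
have $\Phi_w(AE_0)\geq\Phi_w(A)$, with strict inequality unless $A$
contains $E_0$. Since $E/E_0$ is finite, $\Phi_w$ attains a maximum
$\Phi_w^*$ on the open subgroups of $E$. We call the subgroups attaining
it the \textbf{maximisers}.

\begin{prop}\label{prop:Ball}
All open subgroups $A,B\leq E$ satisfy
\begin{equation}\label{eq:Ball}
\Phi_w(A)+\Phi_w(B)\ \leq\ \Phi_w^*+\Phi_w(A\cap B).
\end{equation}
If equality holds, then $\la A,B\ra$ is a maximiser.
\end{prop}

\begin{proof}
Choose an open normal subgroup $N$ of $E$ contained in $A\cap B\cap E_0$.
The finite group $Q=E/N$ acts on $\supp w$. For a $Q$-valued random
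variable $X$, define
$$f(X)\ =\ \log\mu(N)+\Ent(X)-\sum_zw(z)\Ent(Xz).$$
This is a continuous function of the law of $X$; let $f^*$ be its maximum.
If $X$ is uniform on a subgroup $C/N$, then $f(X)=\Phi_w(C)$. For
$q\in Q$ we have $f(qX)=f(X)=f(Xq)$, the second equality because $w$ is
invariant.

Let $X$ and $Y$ be independent. Then
$$\Ent(X)+\Ent(Y)=\Ent(XY)+\Ent(Y\mid XY),$$
and for each $z\in\supp w$,
\begin{align*}
\Ent(Yz)+\Ent(XYz\mid Yz)&=\Ent(XYz)+\Ent(Yz\mid XYz)\\
&\geq\Ent(XYz)+\Ent(Yz\mid XY).
\end{align*}
By independence, $\Ent(XYz\mid Yz)=\sum_{z'}\PP(Yz=z')\Ent(Xz')$. The
invariance of $w$ gives $\sum_zw(z)\PP(Yz=z')=w(z')$, and hence
$$\sum_zw(z)\Ent(XYz\mid Yz)=\sum_zw(z)\Ent(Xz).$$
Combining these relations, we arrive at Ball's inequality
\begin{equation}\label{eq:convolution}
f(X)+f(Y)\ \leq\ f(XY)+\sum_{q}\PP(XY=q)\,f(Y_q),
\end{equation}
where $Y_q$ has the law of $Y$ conditioned on $XY=q$.

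In particular, if $f(X)=f(Y)=f^*$, then $f(XY)=f^*$. Suppose that
$f(Z)=f^*$ and $\PP(Z=1)>0$. Products of independent copies of $Z$
converge in law to the uniform distribution on the subgroup generated by
the support of $Z$. Therefore $f$ takes the value $f^*$ on that uniform
distribution. Such a variable $Z$ exists by translation invariance, so
$f^*=\Phi_w^*$.

Finally, take $X$ and $Y$ uniform on $A/N$ and $B/N$. Each $Y_q$ is then
uniform on a right coset of $(A\cap B)/N$, and~\eqref{eq:convolution}
becomes
$$\Phi_w(A)+\Phi_w(B)\ \leq\ f(XY)+\Phi_w(A\cap B).$$
This proves~\eqref{eq:Ball}. In the case of equality we have $f(XY)=f^*$.
The support of $XY$ contains the identity and generates $\la A,B\ra/N$, so
the previous paragraph shows that $\la A,B\ra$ is a maximiser.
\end{proof}

Let $W$ be a maximiser of largest measure. Applying the proposition with
$A=W$, we find that for every open subgroup $B\leq E$,
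\begin{equation}\label{eq:absorb}
\Phi_w(B)\geq\Phi_w(B\cap W)\quad\Longrightarrow\quad B\leq W.
\end{equation}
In particular $W$ contains all maximisers. We call it the
\textbf{canonical subgroup} and denote it by $W(E,w)$. Being unique, it
satisfies $gW(E,w)g\inv=W(gEg\inv,gw)$ for all $g\in G$.

\begin{lem}\label{lem:monotone}
Let $E'\leq E$ be an open subgroup and let $w'\geq w$ be an
$E'$-invariant weight. Then $W(E',w')\leq W(E,w)$.
\end{lem}

\begin{proof}
Put $B=W(E',w')$ and $C=B\cap W(E,w)$. From
$\Phi_{w'}(B)\geq\Phi_{w'}(C)$ we get
$$\log[B:C]\ \geq\ \sum_zw'(z)\log\frac{|Bz|}{|Cz|}\ \geq\
\sum_zw(z)\log\frac{|Bz|}{|Cz|}.$$
Thus $\Phi_w(B)\geq\Phi_w(C)$ and~\eqref{eq:absorb} applies.
\end{proof}


\section{The isoperimetric gap}\label{sec:gap}

\subsection*{Filters of almost normal subgroups}
Fix a Reiter family $(\nu_x)$ with parameters $(\delta,k)$ and put
$\eta=\delta k$. For an integer $r\geq0$, let $\nu_x^r$ be the pointwise
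maximum of the measures $\nu_y$ with $y\in B(x,r)$. For real $t\geq0$,
define
$$W_x(r,t)\ =\ W\big(G_x^{[r]},\,t\nu_x^r\big).$$
We have $gW_x(r,t)g\inv=W_{gx}(r,t)$, so $W_x(r,t)$ is normal in $G_x$. By
Lemma~\ref{lem:monotone},
\begin{equation}\label{eq:nested}
W_y(r',t')\leq W_x(r,t)\qquad\text{whenever $r'\geq r+\mathrm{dist}(x,y)$
and $t'\geq t$.}
\end{equation}

The constants
$$a_r=\log[U:U^{[r]}],\qquad b_r=r\,|B(o,r)|$$
do not depend on the Reiter family. We have
$\|\nu_o^r-\nu_o\|_1\leq b_r\delta$. If $A\leq U^{[r]}$ and
$z\in\supp\nu_y$ for some $y\in B(o,r)$, then $Az\se\supp\nu_y$ and hence
$\log|Az|\leq k$. Therefore
\begin{equation}\label{eq:error}
0\ \leq\ \sum_z\big(\nu_o^r(z)-\nu_o(z)\big)\log|Az|\ \leq\ b_r\eta
\qquad\text{for all open $A\leq U^{[r]}$.}
\end{equation}

Let $m_r(t)$ be the maximum of $\Phi_{t\nu_o^r}$ over the open subgroups
of $U^{[r]}$. As a function of $t$, it is the maximum of finitely many
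affine functions. It is thus continuous and piecewise affine, and for all
but finitely many $t$ we have
\begin{align}
-m_r'(t)&=\sum_z\nu_o^r(z)\log|W_o(r,t)z|,\label{eq:slope}\\
-t^2\big(m_r(t)/t\big)'&=m_r(t)-t\,m_r'(t)=\log\mu\big(W_o(r,t)\big).
\label{eq:intercept}
\end{align}
The difference $D_r=m_0-m_r$ is non-negative and $D_r(0)=a_r$. Each of
the two formulas above yields one lemma.

\begin{lem}\label{lem:inside}
Let $T>0$ satisfy $b_1\eta T<\log2$. If $W_o(0,T)\leq U^{[1]}$, then $G$
has a compact open normal subgroup.
\end{lem}

\begin{proof}
The group $W_o(0,T)$ competes in the definition of $m_1(T)$. Hence
$D_1(T)\leq b_1\eta T$ by~\eqref{eq:error}. Integrating
\eqref{eq:intercept} and using $D_1\geq0$, we find
$$\int_T^\infty\log\big[W_o(0,t):W_o(1,t)\big]\,\frac{dt}{t^2}\ \leq\
\frac{D_1(T)}T\ \leq\ b_1\eta\ <\ \frac{\log2}T.$$
The index must therefore equal one for some $t$. For this $t$ and for
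adjacent vertices $x,y$, equivariance and~\eqref{eq:nested} give
$$W_x(0,t)=W_x(1,t)\leq W_y(0,t).$$
By symmetry and connectedness, the compact open subgroup $W_x(0,t)$ is
independent of $x$. It is thus normal.
\end{proof}

The second lemma says that most orbits do not depend on $r$. Put
$$\Omega_x(r,t)=\{z\in V \mid W_x(r,t)z\neq W_x(0,t)z\}.$$

\begin{lem}\label{lem:orbits}
For all $x$, $r$ and $T>0$, we have
$$\frac1T\int_0^T\nu_x\big(\Omega_x(r,t)\big)\,dt\ \leq\
\frac1{\log2}\Big(\frac{a_r}T+b_r\eta\Big).$$
\end{lem}

\begin{proof}
We may take $x=o$. Since $W_o(r,t)$ is normal in $W_o(0,t)$, the ratio of
the sizes of their orbits at $z$ is an integer. This integer is at least
two if $z\in\Omega_o(r,t)$. Using~\eqref{eq:error} and~\eqref{eq:slope},
we get for all but finitely many $t$
$$\nu_o\big(\Omega_o(r,t)\big)\log2\ \leq\
\sum_z\nu_o(z)\log\frac{|W_o(0,t)z|}{|W_o(r,t)z|}\ \leq\
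-D_r'(t)+b_r\eta.$$
Integrate, and note that $D_r(0)-D_r(T)\leq a_r$.
\end{proof}

\subsection*{Passing to the limit}
We come to the compactness argument of~\cite{CM}.

\begin{prop}\label{prop:limit}
Assume that $\Gamma$ is thin and that $G$ has no compact open normal
subgroup. Then $G$ has a locally elliptic closed normal subgroup $M$ such
that $M\cap U$ is not contained in $U^{[1]}$.
\end{prop}

\begin{proof}
The group $G$ is not compact, so $\Gamma$ is infinite. By
Lemma~\ref{lem:Reiter}, there is a sequence of Reiter families with
$\eta_i=\delta_ik_i\to0$. We mark the associated objects with a
superscript $i$. Let $T_i=1/(2b_1\eta_i)$; this tends to infinity. As
$\frac12<\log2$, Lemma~\ref{lem:inside} provides elements
$$u_i\in W_o^i(0,T_i)\setminus U^{[1]}.$$
They lie in the compact set $U\setminus U^{[1]}$, in which the sequence
has an accumulation point $u$.

\medskip\noindent
\emph{We claim that for each $L\geq1$, the open subgroup
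$O_L=\la U,\ gug\inv \mid g\in\Sigma^L\ra$ is compact.}

\medskip
For $x\in B(o,L)$ we have $\|\nu_o^i-\nu_x^i\|_1\leq L\eta_i$. By
Lemma~\ref{lem:orbits}, the average over $t\in[0,T_i]$ of the
$\nu_o^i$-measure of $\bigcup_{x\in B(o,L)}\Omega_x^i(2L,t)$ is thus at
most
$$|B(o,L)|\left(\frac{a_{2L}/T_i+b_{2L}\eta_i}{\log2}+L\eta_i\right).$$
This tends to zero. Choose $i$ such that it is less than one and such that
$u_i\inv u\in U^{[L]}$. There are then $t\leq T_i$ and a vertex $z$ with
$$W_x^i(2L,t)z=W_x^i(0,t)z\qquad\text{for all }x\in B(o,L).$$
On the other hand,~\eqref{eq:nested} gives
$$W_x^i(2L,t)\ \leq\ W_o^i(L,t)\ \leq\ W_x^i(0,t).$$
It follows that the groups $W_x^i(0,t)$ with $x\in B(o,L)$ all have the
same finite orbit $W_o^i(L,t)z$. The open subgroup $K$ which they generate
preserves this orbit and is therefore compact. Since $U$ normalises $K$,
the product $KU$ is a compact subgroup.

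Now let $g\in\Sigma^L$. Then
$$gu_ig\inv\in W_{go}^i(0,T_i)\leq W_{go}^i(0,t)\leq K
\qquad\text{and}\qquad
g(u_i\inv u)g\inv\in G_{go}^{[L]}\leq U.$$
Thus $gug\inv\in KU$. Hence $O_L\leq KU$, which proves the claim.

\medskip
The increasing union of the compact open subgroups $O_L$ is an open, hence
closed, locally elliptic subgroup. It contains every conjugate of $u$. We
can therefore take for $M$ the closed normal subgroup generated by $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Suppose that $G$ has a thin Cayley--Abels graph but no compact open normal
subgroup. Choose such a graph $\Gamma$ of least degree.
Propositions~\ref{prop:limit} and~\ref{prop:Milnor} provide a compact
normal subgroup $K$ such that $K\cap U$ is not contained in $U^{[1]}$. By
Lemma~\ref{lem:quotient}, the graph $\Gamma/K$ is thin and has smaller
degree, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graphs}]
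Apply Theorem~\ref{thm:gap} to $G=\Aut(\Gamma)$. If $K$ is a compact open
normal subgroup, its orbits are the required blocks. The discrete group
$G/K$ acts vertex-transitively with finite stabilisers on $\Gamma/K$,
which is quasi-isometric to $\Gamma$. The \v Svarc--Milnor lemma then
completes case~(i).

Otherwise $\Gamma$ is infinite and satisfies~\eqref{eq:iso}. We use the
following case of~\cite[Theorem~2]{MP}. On an infinite $d$-regular graph,
let $\phi(v)$ be the infimum of $|\partial F|/(2d|F|)$ over
$0<|F|\leq v$. Then the walk with holding probability $\frac12$ satisfies
$p_n(x,y)\leq\varepsilon$ as soon as
$$n\ \geq\ 1+\int_4^{4/\varepsilon}\frac{4\,dv}{v\,\phi(v)^2}.$$
For $0<\varepsilon<1$, inequality~\eqref{eq:iso} bounds the right hand
side by a constant times $\log^3(8/\varepsilon)$. This gives~(ii).
\end{proof}


\section{Bounded subdegrees}

\subsection*{The optimal bound}
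For a finite group $G$, Theorem~\ref{thm:close} follows at once from
Section~\ref{sec:canonical}. Take $E=G$ and let $w$ be the constant weight
of total mass $t$ on $G/H$. The canonical subgroup $N$ is normal, and the
theorem is the inequality $\Phi_w(N)\geq\Phi_w(H)$. In general there is no
invariant weight, and we use almost stationary weights instead.

\begin{proof}[Proof of Theorem~\ref{thm:close}]
Fix $t>1$; the first assertion is the case $t=2$.

\medskip\noindent
\emph{We may assume that $G$ is generated by $H$ and a finite set.}

\medskip
Indeed, suppose that for each finite $S\se G$ we have found a suitable
normal subgroup $N_S$ of $\la H,S\ra$. Take an ultrafilter on the finite
subsets of $G$ which contains $\{S \mid g\in S\}$ for each $g\in G$. The
indices $[H:H\cap N_S]$ and $[N_S:H\cap N_S]$ are bounded, so they take
constant values $b$ and $m$ for almost all $S$. The elements lying in
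almost all $N_S$ form a normal subgroup $N$ of $G$. Testing on finite
sets of coset representatives shows that $[H:H\cap N]\leq b$ and
$[N:H\cap N]\leq m$.

\medskip\noindent
\emph{We may assume that $G$ is locally compact and that $H=U$ is a vertex
stabiliser in a Cayley--Abels graph.}

\medskip
Replace $G$ by the closure of its image in $\Sym(G/H)$. This is a
compactly generated totally disconnected locally compact group. The
stabiliser $U$ of the base point has the same orbits as $H$, and these
have at most $n$ elements. Pulling a normal subgroup back to the original
group increases neither index. From now on we use the notation of the
previous sections, for a Cayley--Abels graph with vertex set $G/U$.

\medskip
By the theorem of Schlichting and Bergman--Lenstra, some normal subgroup
is commensurate with $U$. Its closure $E$ is compact, open and normal. In
particular $G$ is unimodular. Consider those elements of the finite group
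$UE/E$ which have finitely many conjugates in $G/E$. By Dietzmann's lemma,
their conjugates generate a finite normal subgroup. After replacing $E$ by
the pre-image of that subgroup, we have:
\begin{equation}\label{eq:infinite}
\text{every $u\in U\setminus E$ has an infinite conjugacy class in $G/E$.}
\end{equation}
Put $\kappa=\log|Eo|$, so that $\log|Az|\leq\kappa$ for all $A\leq E$ and
all $z\in V$.

Consider the random walk which moves from $x$ to a uniform vertex of
$B(x,1)$. For $j\geq1$, run it from $x$ for a time chosen uniformly in
$\{0,\dots,j-1\}$, and then apply an independent Haar-random element of
$E$. Let $\nu_{x,j}$ be the law of the resulting vertex. It is finitely
supported and $E$-invariant, we have $g\nu_{x,j}=\nu_{gx,j}$, and
\begin{equation}\label{eq:stationary}
\Big\|\nu_{o,j}-\frac1{d+1}\sum_{y\in B(o,1)}\nu_{y,j}\Big\|_1\ \leq\
\frac2j.
\end{equation}
Write $\Phi_{x,j}$ for the function on open subgroups of $E$ associated
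with the weight $t\nu_{x,j}$. Since
$\Phi_{gx,j}(gAg\inv)=\Phi_{x,j}(A)$, its maximum $\Phi_j^*$ does not
depend on $x$.

Limits in $j$ will be taken along a fixed non-principal ultrafilter. Call
a sequence $(A_j)$ of open subgroups of $E$ \textbf{extremal} if
$\Phi_j^*-\Phi_{o,j}(A_j)\to0$. We have
$$\Phi_j^*\geq\log\mu(E)-t\kappa\qquad\text{and}\qquad
\Phi_{o,j}(A_j)\leq\log\mu(E)-\log[E:A_j].$$
For an extremal sequence, the limit of $[E:A_j]$ is therefore an integer
not exceeding $e^{t\kappa}$. Choose an extremal sequence $(N_j)$ for which
this integer is largest.

\medskip\noindent
\emph{We claim that $N_j$ is normal in $G$ for almost all $j$.}

\medskip
By~\eqref{eq:stationary},
$$\frac1{d+1}\sum_{y\in B(o,1)}\big(\Phi_j^*-\Phi_{y,j}(N_j)\big)\ \leq\
\Phi_j^*-\Phi_{o,j}(N_j)+\frac{2t\kappa}j.$$
The summands are non-negative, so each of them tends to zero. Hence
$(g_jN_jg_j\inv)$ is extremal for any sequence $g_j\in\Sigma$.
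By~\eqref{eq:Ball}, so is $(N_j\cap g_jN_jg_j\inv)$. The choice of $(N_j)$
now forces $N_j\leq g_jN_jg_j\inv$ for almost all $j$, and equality holds
because the two groups have the same index in $E$. As $\Sigma$ generates
$G$, we can choose $g_j$ outside the normaliser of $N_j$ whenever $N_j$ is
not normal. The claim follows.

\medskip
The integers $m=[N_j:N_j\cap U]\leq e^\kappa$ and
$b=[U:N_j\cap U]=m/\mu(N_j)$ are constant for almost all $j$. All orbits
of the normal subgroup $N_j$ have size $m$, and so
\begin{equation}\label{eq:value}
\lim\Phi_j^*\ =\ \lim\Phi_{o,j}(N_j)\ =\ -\log b-(t-1)\log m.
\end{equation}

It remains to compare this with the value at $A=U\cap E$. Let $a=[U:A]$.
Call a vertex $z$ \textbf{generic} if $U\cap G_z\leq E$. In that case
$|Az|=|Uz|/a\leq n/a$.

\medskip\noindent
\emph{We claim that the $\nu_{o,j}$-measure of the generic vertices tends
to one.}

\medskip
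If $z=go$ is not generic, then $g\inv ug\in U$ for some
$u\in U\setminus E$. The position of the walk at time $i$ can be written
$g_1\cdots g_io$, with the $g_l$ independent and uniform in $\Sigma$.
Denote images in $G/E$ by a bar and let $g=eg_1\cdots g_i$ with $e\in E$.
Then $\bar g\inv\bar u\bar g$ is the position at time $i$ of a symmetric
irreducible Markov chain on the conjugacy class of $\bar u$. That class is
infinite by~\eqref{eq:infinite}, so the chain is not positive recurrent.
The probability that it lies in the finite set $\bar U$ thus tends to
zero. There are only finitely many possibilities for $\bar u$, whence the
claim.

\medskip
We conclude that
$$\lim\Phi_j^*\ \geq\ \lim\Phi_{o,j}(A)\ \geq\ -\log a-t\log(n/a)\ \geq\
-t\log n.$$
In view of~\eqref{eq:value}, this means $b\,m^{t-1}\leq n^t$. Thus
$N=N_j$ has the required property for almost all $j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BFC}]
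Let $\Delta$ be the diagonal of $G\times G$. Its intersection with its
conjugate by $(g,h)$ is the diagonal copy of the centraliser of $hg\inv$,
which has index at most $n$. Let $N\lhd G\times G$ be given by
Theorem~\ref{thm:close} and put $K=\{g \mid (g,g)\in N\}$. Then $K$ is
normal and $[G:K]=[\Delta:\Delta\cap N]$. Taking commutators with
$G\times1$ shows that $[G,K]\times1\leq N$. This group meets $\Delta$
trivially, so $|[G,K]|\leq[N:\Delta\cap N]$.
\end{proof}

The following adapts the familiar extremal configuration of the problem
for subsets.

\begin{example}\label{ex:sharp}
Let $j\geq2$ and $r=2^{j-2}$. Let $X=\FF_2^j\setminus\{0\}$ and let
$Y\se X$ be the complement of a hyperplane, so that $|X|=4r-1$ and
$|Y|=2r$. With $S=\mathrm{Alt}(5)$, put
$$G=S^X\rtimes\mathbf{GL}_j(\FF_2),\qquad H=S^Y.$$
Distinct translates of $Y$ meet in $r$ points. Hence the hypothesis of
Theorem~\ref{thm:close} holds with $n=60^r$. Every non-trivial normal
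subgroup $N$ of $G$ contains $S^X$, and so satisfies
$[N:H\cap N]\geq60^{2r-1}$. For $N=1$ we have $[H:H\cap N]=60^{2r}$. In
all cases the product of the two indices is at least $n^2/60$.
\end{example}

\subsection*{Open problems}
The compactness argument of Proposition~\ref{prop:limit} gives no control
over the constant in~\eqref{eq:iso}.

\begin{question}
In Theorem~\ref{thm:gap}, can $c$ be chosen to depend only on the degree
of $\Gamma$?
\end{question}

The lamplighter graph is extremal for both estimates of
Corollary~\ref{cor:graphs}. It might be extremal for entropy as well.

\begin{question}
Assume that $G$ has no compact open normal subgroup. Is the entropy of the
simple random walk on $\Gamma$ at time $n$ bounded below by a positive
multiple of $\sqrt n$?
\end{question}

\end{document}
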